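\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\alg}{\textsf{GirthSampler}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}

\title{Generating Random Networks Without Short Cycles\\ At and Beyond the Critical Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bayati, Montanari and Saberi showed how to sample an almost uniform graph with $n$ vertices, $m$ edges and no cycle of length at most $k$, for $m$ up to about $n^{1+1/[2k(k+3)]}$. We give a polynomial-time sampler for $m$ up to order $n(n\log n)^{1/(k-1)}$ when $k$ is even, and up to order $n^{1+1/(k-1)}$ when $k$ is odd. Every graph is produced with the correct probability up to an exponentially small relative error. For $k=4$ the sampler covers all average degrees $d$ with $d^3\le(\frac13-\eps)n\log n$, and we prove that the model has a phase transition at the constant $\frac13$. The main tool is a spectral gap criterion for Glauber dynamics that needs a curvature bound only on the states reached after a burn-in.

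\smallskip\noindent\textit{Key words:} random graphs, girth, Glauber dynamics, phase transition.
\end{abstract}

\section{Introduction}

Uniformly random graphs with a prescribed property serve as null models for network data and as building blocks for error-correcting codes. A basic property of this kind is the absence of cycles of length at most $k$. Once the average degree $d$ is a power of the number $n$ of vertices, this property is too rare for rejection sampling.

\citet{BMS} gave a sequential algorithm for $d=O(n^\alpha)$ with total variation error $O(n^{-1/2+k(k+3)\alpha})$. This error vanishes when $\alpha<1/[2k(k+3)]$. The natural scale of the problem is much larger. It is the \emph{critical density} $d^{k-1}\asymp n$, where a typical edge of an unconstrained random graph begins to lie on a $k$-cycle. We reach this scale for every $k$ and pass it for every even $k$.

\subsection{Contributions}

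Our algorithm, \alg, runs in time polynomial in $n$ and $\log(1/\tau)$ and returns each graph with the uniform probability up to a factor $1\pm\tau$. The table compares the admissible numbers of edges.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline
 & \citet{BMS} & Theorem \ref{thm:main}\\
\hline
$k=3$ & $n^{1+1/36}$ & $0.326\,n^{3/2}$\\
$k=4$ & $n^{1+1/56}$ & $\frac n2\big((\frac13-\eps)n\log n\big)^{1/3}$\\
odd $k$ & $n^{1+1/[2k(k+3)]}$ & $\Theta(n^{1+1/(k-1)})$\\
even $k$ & $n^{1+1/[2k(k+3)]}$ & $\Theta(n(n\log n)^{1/(k-1)})$\\
\hline
\end{tabular}
\end{center}

For $k=4$ we also find the asymptotics of the logarithm of the number of graphs at $d^3\sim cn\log n$, for every $c>0$. The Poisson approximation to this number is correct exactly when $c\le1/3$. The sampler therefore covers the interior of the entire Poisson phase.

\subsection{Organization of the Paper}

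After reviewing earlier work in \S\ref{sec:lit}, we state the results in \S\ref{sec:alg} and explain the idea in \S\ref{sec:idea}. The analysis occupies \S\ref{sec:analysis}, and \S\ref{sec:time} bounds the running time. The phase transition is proved in \S\ref{sec:sharp}, and \S\ref{sec:open} lists what remains open.

\section{Related Literature}\label{sec:lit}

The closest sampling result is due to \citet{JPPS1}, who treat $G(n,p)$ conditioned on having no triangle. They prove that Glauber dynamics mixes in $O(n^2\log n)$ steps for $p\le cn^{-1/2}$ with $c<1/\sqrt2$. For $p\ge Cn^{-1/2}$ with $C$ large, they prove slow mixing and give a different efficient sampler. Our Lemma \ref{lem:gap} extends polynomial mixing to all $c<1$. Their proof of fast mixing combines path coupling with burn-in, an idea of \citet{DF}. We keep the burn-in and replace the coupling. For $k\ge4$ we know of no earlier sampler that goes beyond the range of \citet{BMS}.

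The logarithm of the probability of avoiding a subgraph at the critical density was determined by \citet{JPPS2} and \citet{KP}. The latter also show that even cycles have no phase transition at that scale. The transition found here lies a factor $(\log n)^{1/3}$ higher in $d$. It is related to the random Tur\'an problem \citep{KKS,MS}, in which the largest $C_4$-free subgraph of $G(n,p)$ changes its behavior at $p=n^{-1/3+o(1)}$. We use the container argument of \citet{KW} and a blow-up construction of \citet{MS}. For even $k$, our range has the same order as the final size of the $C_k$-free process \citep{BK,Warnke}.

Our spectral argument starts from a Bochner-type inequality \citep{BCDP,KKO}. \citet{Chen} proved a gap criterion for downward-closed families that assumes a matrix inequality at \emph{every} configuration. \citet{Gobel} rederived it by the Bochner method, and Step 1 in \S\ref{sec:gap} is their calculation. We show that the matrix inequality is needed only after a burn-in, and we verify it for graphs of large girth. Edge counts are estimated by the occupancy method of \citet{DJPR}.

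\section{Algorithm \alg\ and Main Result}\label{sec:alg}

Fix $k\ge3$. Let $\Omega$ be the set of graphs on $[n]$ with no cycle of length at most $k$, and let $\G_{n,m,k}$ consist of those with $m$ edges. Graphs are identified with their edge sets. Put $N=\binom n2$ and $d=2m/n$. A pair of vertices is \emph{open} in $G\in\Omega$ if their distance is at least $k$. These are exactly the pairs that can be added to $G$, and $Q(G)$ denotes the set of them.

Define
\[
c_4=\frac13,\qquad c_k=\frac1{(k-1)(2k-3)}\quad\text{for even }k\ge6.
\]
For odd $k$, let $c_k$ be the root of $(k-1)c\,e^{(k-1)c}=2^{k-2}$, so that $c_3=0.426\ldots$. Set $\ell_n=\log n$ for even $k$ and $\ell_n=1$ for odd $k$. Fix $0<\eps<c_k$ and put
\[
\psi(x)=\frac xn\exp\Big(\frac{x^{k-1}}n\Big),\qquad d_*=\big((c_k-\eps/2)\,n\ell_n\big)^{1/(k-1)},\qquad \Lambda=\psi(d_*).
\]
Throughout, $n$ is large in terms of $k$ and $\eps$, and implicit constants may depend on both.

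A \emph{Glauber step} with parameter $\lambda$ picks a uniform pair $e$ and deletes it from $G$ if it is present. Then, if $e$ is open, it adds $e$ with probability $\lambda/(1+\lambda)$.

\medskip\noindent\textbf{Algorithm \alg.} The input is $n$, $m$ and $\tau\in(0,1)$, and $C=C(k,\eps)$ is a large constant. Repeat the following round until it succeeds.
\begin{enumerate}
\item Choose $i$ uniformly from $\{0,\dots,\lceil N\log N\rceil\}$ and set $\lambda=\Lambda e^{-i/N}$.
\item Starting from the empty graph, make $\lceil CN(N\log n+\log(1/\tau))\rceil$ Glauber steps.
\item If the resulting graph has exactly $m$ edges, return it.
\end{enumerate}

\begin{theorem}\label{thm:main}
Suppose that $m\ge1$ and $d^{k-1}\le(c_k-\eps)\,n\ell_n$. Then each round of \alg\ succeeds with probability $\Omega(1/(n^4m\log n))$, and for every $G\in\G_{n,m,k}$,
\[
\frac{1-\tau}{|\G_{n,m,k}|}\le\P(\text{the output is }G)\le\frac{1+\tau}{|\G_{n,m,k}|}.
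\]
\end{theorem}

\begin{theorem}\label{thm:time}
Under the same conditions, the expected running time of \alg\ is polynomial in $n$ and $\log(1/\tau)$, with a degree that does not depend on $k$ or $\eps$.
\end{theorem}

The next theorem shows that $c_4=1/3$ is a threshold of the model itself.

\begin{theorem}\label{thm:count}
Fix $c>0$ and suppose that $d^3=(c+o(1))n\log n$. Then
\[
\frac{\log|\G_{n,m,4}|}{m\log n}\longrightarrow
\begin{cases}
\frac23-\frac c4,& c\le\frac13,\\[2pt]
\frac13+\frac14(3c)^{-1/3},& c\ge\frac13.
\end{cases}
\]
\end{theorem}

The first expression is the value given by the Poisson approximation $\binom Nm e^{-d^3/6-d^4/8}$. The second is strictly larger than the first when $c>1/3$.

\section{The Intuition Behind \alg}\label{sec:idea}

Two open pairs \emph{conflict} if adding both creates a short cycle. A coupling argument counts conflicts, and it fails above a constant multiple of the critical density. The Bochner method depends only on the least eigenvalue of the conflict matrix. The pairs $xy$ and $uv$ conflict when $\dist(x,u)+\dist(y,v)\le k-2$, so this matrix is close to $\sum_{a+b=k-2}A^a\otimes A^b$, where $A$ is the adjacency matrix. If $s$ and $t$ range over the eigenvalues of $A$, the eigenvalues of this sum are
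\begin{equation}\label{eq:h}
\sum_{a+b=k-2}s^at^b=(k-1)\int_0^1\big(us+(1-u)t\big)^{k-2}du.
\end{equation}
For even $k$ they are all nonnegative.

The approximation fails on some graphs, but the dynamics leaves those graphs quickly. An eigenfunction with a small eigenvalue therefore has almost no mass on them. This forbids the eigenvalues from taking one particular constant value. The spectral gap starts above that value when $\lambda$ is tiny, and by continuity it cannot cross it as $\lambda$ grows.

\section{Analysis of \alg\ and Proof of Theorem \ref{thm:main}}\label{sec:analysis}

Let $\mu_\lambda(G)=\lambda^{|G|}/Z(\lambda)$ for $G\in\Omega$, where $Z(\lambda)$ is the normalizing constant. Expectations are under $\mu_\lambda$ unless the context says otherwise. Put $\bar d(\lambda)=2\E|G|/n$, which is continuous and increasing in $\lambda$.

We work in continuous time. Every pair carries two independent Poisson clocks. A \emph{death clock} of rate $1$ deletes the pair, and a \emph{birth clock} of rate $\lambda$ adds it if it is open. The resulting process $(G_t)$ is irreducible and reversible for $\mu_\lambda$. Its generator $L$ has Dirichlet form
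\[
\cE(f)=-\E[fLf]=\E\sum_{e\in G}\big(f(G)-f(G-e)\big)^2=\lambda\E\sum_{e\in Q(G)}\big(f(G+e)-f(G)\big)^2.
\]
Let $\gap(\lambda)$ be the least positive eigenvalue of $-L$, so that $\gap(\lambda)\operatorname{Var}f\le\cE(f)$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\omega(1)}$, uniformly in $\lambda$ and in the initial graph.

Theorem \ref{thm:main} rests on two lemmas.

\begin{lemma}\label{lem:gap}
There is $\gamma=\gamma(k,\eps)\in(0,1)$ such that $\gap(\lambda)\ge\gamma$ for all $0<\lambda\le\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:density}
If $x=\Omega(n^{1/(k-1)})$ and $x\le d_*$, then $\bar d(\psi(x))\ge(1-o(1))x$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:density} gives $\bar d(\Lambda)\ge d$. Since $\E|G|\le\lambda N$, there is $\lambda_m\in[1/N,\Lambda]$ at which $\E|G|=m$. We claim that
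\begin{equation}\label{eq:mass}
\pi:=\mu_{\lambda_m}(|G|=m)\ge\frac\gamma{8Nm}.
\end{equation}
We may assume $\pi\le1/2$. Then $\E(|G|-m)_+=\E(m-|G|)_+\ge1/4$, so each of the events $|G|>m$ and $|G|<m$ has probability at least $1/(4N)$. The indicator $f$ of $|G|\ge m$ thus has variance at least $1/(8N)$, while $\cE(f)=m\pi$. Lemma \ref{lem:gap} gives \eqref{eq:mass}.

One of the values $\lambda$ used by the algorithm lies in $[e^{-1/N}\lambda_m,\lambda_m]$. For this value, $\mu_\lambda(|G|=m)\ge\pi/e$.

A Glauber step has transition matrix $P=I+L/((1+\lambda)N)$. It is an average of orthogonal projections in $L^2(\mu_\lambda)$, so its nontrivial eigenvalues lie in $[0,1-\gamma/(2N)]$. Hence
\[
\Big|\frac{P^s(\emptyset,G)}{\mu_\lambda(G)}-1\Big|\le\frac{e^{-\gamma s/(2N)}}{\min_H\mu_\lambda(H)}.
\]
Every $\lambda$ used lies in $[N^{-2},1]$, so the minimum is at least $(\lambda/2)^N=e^{-O(N\log n)}$. For large $C$, the right side is at most $\tau/3$ at the end of a round. Each $\mu_\lambda$ is constant on $\G_{n,m,k}$, and both assertions follow.
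\end{proof}

\subsection{The Spectral Gap: Proof of Lemma \ref{lem:gap}}\label{sec:gap}

The \emph{conflict matrix} $K_G$ is indexed by $Q(G)$. Its $(e,g)$ entry is $1$ if $g\notin Q(G+e)$ and $0$ otherwise. It is symmetric, has unit diagonal, and has operator norm at most $N$.

\paragraph{Step 1: The Bochner inequality.}
For $f:\Omega\to\mathbb R$, let $F=F(G)$ be the vector with entries $F_e=f(G+e)-f(G)$, $e\in Q(G)$. Thus $\cE(f)=\lambda\E\|F\|^2$. We claim that
\begin{equation}\label{eq:bochner}
\E(Lf)^2\ge\lambda\,\E\big[F^\top(I+\lambda K_G)F\big].
\end{equation}
Let $L_e$ generate the dynamics restricted to $\Omega_e=\{G:e\in Q(G)\}$. Comparing the moves available at $G$ and at $G+e$ gives
\[
Lf(G+e)-Lf(G)=L_eF_e(G)-F_e(G)-\lambda(K_GF)_e\qquad(G\in\Omega_e).
\]
Multiply by $-\lambda\mu_\lambda(G)F_e(G)$ and sum over $e$ and $G$. By polarization of $\cE$, the left side becomes $\E(Lf)^2$. The terms containing $L_e$ contribute a nonnegative amount, because $L_e$ is reversible for the restriction of $\mu_\lambda$ to $\Omega_e$. This proves \eqref{eq:bochner}.

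\paragraph{Step 2: Burn-in.}
Put $T_0=\lceil3\log n\rceil$, $T=3T_0$ and $p=\Lambda+n^{-3}$. Define
\[
D=\begin{cases}n^{1/3}\log^8n,&k=4,\\ 2np,&k\ne4,\end{cases}
\qquad\qquad\rho=D^{k-3}\log^2n+\frac{D^{2k-4}}n.
\]
For $k=4$ we have $\Lambda=n^{-1/3-\eps/2+o(1)}$. For even $k\ge6$ we have $D=n^{2/(2k-3)-\eps/2+o(1)}$, and for odd $k$ we have $D\asymp n^{1/(k-1)}$. In every case,
\begin{equation}\label{eq:small}
\Lambda\rho\le n^{-\Omega(1)}\qquad\text{and}\qquad\sqrt D\le n^{1/(k-1)-\Omega(1)}.
\end{equation}
Call $G$ \emph{$\delta$-stable} if $\Lambda K_H\succeq-(1-\delta)I$ for every $H\subseteq G$. The next lemma is proved in \S\ref{sec:conflict} and \S\ref{sec:four}.

\begin{lemma}\label{lem:burn}
There is $\delta=\delta(k,\eps)\in(0,1)$ such that, for every $\lambda\le\Lambda$ and every initial graph, w.o.p.\ $G_T$ is $\delta$-stable and has maximum degree $\Delta(G_T)\le D$.
\end{lemma}

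\paragraph{Step 3: A forbidden eigenvalue.}
Let $\lambda\le\Lambda$ and $\theta=\delta/2$. Suppose that $-Lf=\theta f$ with $\E f^2=1$. Let $B$ be the set of graphs that are not $\delta$-stable, and let $P_T=e^{TL}$. By Jensen's inequality, reversibility and Lemma \ref{lem:burn},
\[
\E[\one_Bf^2]=e^{2\theta T}\E[\one_B(P_Tf)^2]\le e^T\E[\one_BP_T(f^2)]=e^T\E[f^2P_T\one_B]=n^{-\omega(1)}.
\]
The set $B$ is closed under adding open pairs, and $\lambda\mu_\lambda(G)=\mu_\lambda(G+e)$. The bound $F_e^2\le2f(G)^2+2f(G+e)^2$ therefore gives
\[
\lambda\E[\one_B\|F\|^2]\le4N\,\E[\one_Bf^2]=n^{-\omega(1)}.
\]
We have $I+\lambda K_G\succeq\delta I$ outside $B$, and $I+\lambda K_G\succeq(\delta-N)I$ on $B$. So \eqref{eq:bochner} yields $\theta^2\ge\delta\theta-n^{-\omega(1)}$, which is false for $\theta=\delta/2$. Hence $\delta/2$ is not an eigenvalue of $-L$ for any $\lambda\le\Lambda$.

\paragraph{Step 4: Continuity.}
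If $\lambda\le1/(4N)$, then $I+\lambda K_G\succeq\frac34I$ for all $G$. Applying \eqref{eq:bochner} to an eigenfunction gives $\gap(\lambda)\ge3/4$. The gap is continuous on $(0,\Lambda]$ and never equals $\delta/2$, so it exceeds $\gamma=\delta/2$ throughout. \qed

\subsection{The Conflict Matrix and Proof of Lemma \ref{lem:burn} for $k\ne4$}\label{sec:conflict}

Let $H\in\Omega$ have adjacency matrix $A$, and let $A_a$ be the $0$--$1$ matrix of the pairs at distance exactly $a$. Regard a vector $F$ on $Q(H)$ as a symmetric $n\times n$ matrix $X$ that vanishes off the open pairs. Then $\tr X^2=2\|F\|^2$.

For open pairs $xy$ and $uv$, the entry $K_H(xy,uv)$ is $1$ exactly when one of the sums
\[
\dist(x,u)+\dist(y,v),\qquad\dist(x,v)+\dist(y,u)
\]
is at most $k-2$. They cannot both be, since their total is at least $2\dist(x,y)\ge2k$. Consequently
\begin{equation}\label{eq:K}
F^\top K_HF=\frac12\sum_{a+b\le k-2}\tr(XA_aXA_b).
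\end{equation}
If $\tilde X$ is $X$ written in an orthonormal eigenbasis of $A$, with eigenvalues $\alpha_i$, then
\begin{equation}\label{eq:diag}
\tr(XA^aXA^b)=\sum_{i,j}\tilde X_{ij}^2\,\alpha_i^a\alpha_j^b.
\end{equation}

Now let $k\ne4$. A pair belongs to $G_T$ only if neither of its clocks has rung, or its last ring was a birth. We can therefore couple so that $G_T\subseteq R$, where $R\sim G(n,p)$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:R}
For $k\ne4$, w.o.p.\ $\Delta(R)\le D$ and every subgraph of $R$ has these two properties.
\begin{itemize}
\item[(a)] $\|A^a-A_a\|=O(D^{a-1}\log^2n+D^{2a}/n)$ for $1\le a\le k-2$.
\item[(b)] Every eigenvalue of $A$ is at least $-(1+o(1))np/2$.
\end{itemize}
\end{lemma}

Let $H\subseteq G_T$. We have $\|A_a\|,\|A^a\|\le D^a$, and $|\tr(XYXY')|\le\|Y\|\|Y'\|\tr X^2$ for any matrices $Y,Y'$. In \eqref{eq:K}, drop the terms with $a+b<k-2$ and replace $A_a$ by $A^a$ in the others. By (a), this changes the sum by $O(\rho)\|F\|^2$.

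For even $k$, the remaining sum is nonnegative by \eqref{eq:diag} and \eqref{eq:h}. Thus $\Lambda K_H\succeq-o(1)I$ by \eqref{eq:small}. For odd $k$, the same two identities and (b) give
\[
\Lambda K_H\succeq-\big((k-1)\Lambda^{k-1}(n/2)^{k-2}+o(1)\big)I.
\]
With $c=c_k-\eps/2$, the main term equals $(k-1)c\,e^{(k-1)c}/2^{k-2}$, a constant smaller than $1$. This proves Lemma \ref{lem:burn} for $k\ne4$. \qed

\subsection{Controlling the Degrees and Proof of Lemma \ref{lem:burn} for $k=4$}\label{sec:four}

For $k=4$ we have the exact identity $A_2=A^2-\operatorname{diag}(\deg)$. Moreover,
\[
1+s+t+s^2+st+t^2=\tfrac12\big((s+t)^2+(s+1)^2+(t+1)^2\big)\ge0.
\]
So \eqref{eq:K} and \eqref{eq:diag} give $K_H\succeq-2\Delta(H)I$. Since $\Lambda D=o(1)$, it suffices to show that $\Delta(G_T)\le D$ w.o.p. Comparison with $G(n,p)$ is not enough here, as its degrees are close to $n^{2/3}$.

We use two more lemmas, both proved in Appendix \ref{app}. Say that a graph $\Gamma$ is \emph{$(w,\beta)$-dense} if every vertex set $W$ with $|W|\ge w$ contains a vertex with at least $\beta|W|$ neighbors in $W$. Let $Z_\Gamma(\lambda)=\sum_J\lambda^{|J|}$, where $J$ ranges over the independent sets of $\Gamma$.

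\begin{lemma}\label{lem:KW}
Let $\Gamma$ be $(w,\beta)$-dense with at most $n$ vertices, where $w\ge1$ and $0<\beta<1$. Put $r=\lceil\beta^{-1}\log n\rceil$.
\begin{itemize}
\item[(a)] There are at most $(n+1)^r$ sets (``containers''), each of size at most $w+r$, such that every independent set lies in one of them.
\item[(b)] $Z_\Gamma(\lambda)\le e^{\lambda w}\sum_{j=0}^n(\lambda n)^je^{-\beta\binom j2}/j!$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:radius}
W.o.p.\ every $C_4$-free subgraph of $G(n,n^{-1/3})$ has $\|A\|\le\sigma:=n^{1/3}\log^5n$.
\end{lemma}

A pair is present at some time in $[T_0,T]$ only if its death clock is silent on $[0,T_0]$ or its birth clock rings in $[0,T]$. These events are independent over pairs, and each pair qualifies with probability at most $n^{-3}+\lambda T\le n^{-1/3}$. Hence w.o.p.\ $\|A(G_t)\|\le\sigma$ for all $t\in[T_0,T]$.

\medskip\noindent\textbf{Claim.} \emph{Fix $M\in[D,n]$ and an integer $i\ge1$. W.o.p.\ the following implication holds. If $\|A(G_t)\|\le\sigma$ and $\Delta(G_t)\le M$ throughout $[i-1,i]$, then at each time in $[i,i+1]$ each vertex has at most $M/20$ edges that were born after time $i$.}

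\begin{proof}
Let $S$ be the set of edges of $G_i$ whose death clocks are silent on $[i,i+1]$. Let $\Gamma$ join two vertices if they have a common neighbor in $S$. Put
\[
w=\Big\lceil\frac M{200\lambda}\Big\rceil,\qquad\varphi=\frac{w^2}{10\sigma}.
\]
Then $\sigma=o(\lambda w)$ and $n=o(\varphi)$. We first show that $\Gamma$ is $(w,\Omega(1/\sigma))$-dense. This is vacuous if $w>n$. Otherwise fix a set $W$ of size $w$, and let
\[
\Phi(G)=\|A(G)\one_W\|^2=\sum_z\deg_W(z)^2,
\]
where $\deg_W(z)$ counts the neighbors of $z$ in $W$.

\emph{The value of $\Phi$ reaches $\varphi$.} Suppose that $\|A\|\le\sigma$ and $\Phi<\varphi$. The number of ordered pairs of $W$ at distance at most $3$ is then at most
\[
\one_W^\top(I+A+A^2+A^3)\one_W\le w+\sigma w+\varphi+\sigma\varphi\le w^2/2.
\]
So edges inside $W$ are born at rate at least $\lambda w^2/4$. The set $W$ spans at most $\sigma w/2=o(\lambda w^2)$ edges, and this also bounds the rate at which they die. For these conditions to last throughout $[i-1,i]$, there must be fewer than $\lambda w^2/8$ births or more than $\lambda w^2/16$ deaths inside $W$. By Poisson tail bounds, this has probability $e^{-\Omega(\lambda w^2)}=e^{-\Omega(wM)}$.

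\emph{Many paths survive.} Condition on the first time in $[i-1,i]$ at which $\Phi\ge\varphi$, and on the graph at that time. We may assume that its maximum degree is at most $M$. Let $Y_0=\sum_z\binom{\deg_W(z)}2$ count its two-edge paths with both ends in $W$. Then $Y_0\ge(\Phi-n)/4\ge\varphi/8$. These paths have distinct pairs of ends, since there is no $4$-cycle.

Each edge independently survives until time $i+1$ with probability at least $e^{-2}$, and the surviving edges belong to $S$. Let $Y$ count the surviving paths. Janson's inequality \citep[Theorem 2.14]{JLR} gives $\P(Y\le\E Y/2)\le\exp(-(\E Y)^2/(8\bar\Delta))$, where $\bar\Delta$ is any upper bound on the number of ordered pairs of paths, possibly equal, that share an edge. Taking $\bar\Delta=4MY_0$, we get $Y\ge e^{-4}\varphi/16$ except with probability $e^{-\Omega(\varphi/M)}$.

Now $\varphi/M\ge w/(2000\lambda\sigma)\ge wn^{\Omega(1)}$. Both failure probabilities therefore allow a union bound over the at most $n^w$ sets $W$. So w.o.p., under the hypothesis of the claim, every $w$-set spans $\Omega(w^2/\sigma)$ edges of $\Gamma$. Averaging over $w$-subsets shows that $\Gamma$ is $(w,\Omega(1/\sigma))$-dense.

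\emph{Few new edges fit.} Lemma \ref{lem:KW}(a) gives $e^{O(\sigma\log^2n)}=e^{o(M)}$ containers of size at most $2w$. They depend only on $S$, so they are independent of the birth clocks after time $i$. The number of birth rings during $[i,i+1]$ between a given vertex $x$ and a given container is Poisson with mean at most $2\lambda w\le M/50$. W.o.p.\ all these numbers are at most $M/20$.

At any time in $[i,i+1]$, the vertices joined to $x$ by edges born after time $i$ are independent in $\Gamma$, for otherwise there would be a $4$-cycle. They lie in one container, and the claim follows.
\end{proof}

Suppose that $\Delta(G_t)\le M$ on $[s,T]$, where $s\ge T_0$ is an integer and $M\ge D$. By Chernoff's bound, w.o.p.\ at most $\Delta(G_i)/2+M/20$ edges at any vertex survive from time $i$ to time $i+1$. With the claim, for $s+1\le i<T$ we get
\[
\Delta(G_{i+1})\le\tfrac12\Delta(G_i)+\tfrac1{10}M,\qquad\max_{t\in[i,i+1]}\Delta(G_t)\le\Delta(G_i)+\tfrac1{20}M.
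\]
Hence $\Delta(G_i)\le0.45M$ for $i\ge s+3$, and $\Delta(G_t)\le M/2$ on $[s+3,T]$. Start with $M=n$ and $s=T_0$, and repeat this halving while $M\ge D$. It takes at most $3\log_2n\le T-T_0$ units of time, so w.o.p.\ $\Delta(G_T)\le D$. \qed

\subsection{The Number of Edges and Proof of Lemma \ref{lem:density}}\label{sec:density}

The last two auxiliary lemmas are also proved in Appendix \ref{app}. The \emph{hard-core model} on a graph $\Gamma$ picks an independent set $J$ with probability $\lambda^{|J|}/Z_\Gamma(\lambda)$.

\begin{lemma}\label{lem:conc}
Suppose that $\gap(\lambda)\ge\kappa$, where $\kappa\in(0,1]$ may depend on $n$. Let $h:\Omega\to[0,n]$ and $v\ge1$ satisfy $\sum_{e\in G}(h(G)-h(G-e))^2\le v$ w.o.p.\ under $\mu_\lambda$. Then for each fixed $\eta>0$, w.o.p.\ $|h-\E h|\le n^\eta\sqrt{v/\kappa}$.
\end{lemma}

\begin{lemma}\label{lem:occ}
Suppose that $\Gamma$ has maximum degree at most $\Delta_\Gamma$, and that any two vertices have at most $t$ common neighbors. Then the expected fraction $\alpha$ of vertices in a hard-core set satisfies
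\[
\alpha\ge\lambda\exp\big(-\lambda-(1+\lambda)^{t+2}\alpha\Delta_\Gamma\big).
\]
\end{lemma}

Let $\lambda=\psi(x)$ and $G\sim\mu_\lambda$. Starting the dynamics from $\mu_\lambda$ in Lemma \ref{lem:burn} shows that $\Delta(G)\le D$ w.o.p. Apply Lemma \ref{lem:conc} to the degree of a vertex, with $v=D$. By symmetry and \eqref{eq:small},
\begin{equation}\label{eq:deg}
\text{w.o.p.\ every degree is }\bar d(\lambda)+o(n^{1/(k-1)}).
\end{equation}

Next fix two vertices, and let $h$ count the vertices within distance $k-2$ of both. Averaging over the two vertices gives $\E h=O(\rho)$. Each counted vertex is certified by at most $2k$ edges, so $\sum_{e\in G}(h(G)-h(G-e))\le2k\,h(G)$. Deleting $e$ affects only vertices within distance $k-3$ of $e$, so each summand is $O(D^{k-3})$ when $\Delta(G)\le D$. In that case,
\[
\sum_{e\in G}\Big(\sqrt{h(G)}-\sqrt{h(G-e)}\Big)^2=O(D^{k-3}).
\]
Lemma \ref{lem:conc}, applied to $\sqrt h$, shows that w.o.p.\ $h\le t:=n^\eta\rho$ for all pairs. By \eqref{eq:small}, we can fix $\eta>0$ so that $\Lambda t=o(1)$.

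Fix a vertex $y$. Let $\Gamma_y$ be the graph on $[n]\setminus\{y\}$ that joins vertices at distance at most $k-2$ in $G-y$. Given $G-y$, the neighborhood of $y$ is a hard-core set in $\Gamma_y$. We may assume that $\bar d(\lambda)\le x$. Then w.o.p.\ $\Gamma_y$ has maximum degree at most $(1+o(1))x^{k-2}$ and codegrees at most $t$. Lemma \ref{lem:occ} gives
\[
\alpha n\ge(1-o(1))\,x\exp\Big(\frac{x^{k-2}}n\big(x-(1+o(1))\alpha n\big)\Big).
\]
This forces $\alpha n\ge(1-o(1))x$. Taking the expectation over $G-y$ proves Lemma \ref{lem:density}. \qed

\section{Running Time of \alg\ and Proof of Theorem \ref{thm:time}}\label{sec:time}

We count a biased coin flip as one operation. A breadth-first search decides in $O(n^2)$ operations whether a pair is open. One round thus costs $O(n^4(n^2\log n+\log(1/\tau)))$ operations. By Theorem \ref{thm:main}, the expected number of rounds is $O(n^4m\log n)$. \qed

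We have not optimized this bound. Within its own range, the $O(n^2m)$ algorithm of \citet{BMS} is faster.

\section{The Phase Transition for $k=4$}\label{sec:sharp}

Throughout this section $k=4$. We use the following construction \citep{MS}. For a prime $q$, the incidence graph of the projective plane of order $q$ is $(q+1)$-regular, has $2(q^2+q+1)$ vertices, and has girth $6$. A \emph{$(q,t)$-lift} replaces each vertex by $t$ vertices and each edge by a matching between the two corresponding $t$-sets. A cycle in a lift projects to a closed non-backtracking walk, so every lift has girth at least $6$.

\subsection{Proof of Theorem \ref{thm:count}}

\paragraph{Step 1: The mean degree.}
Fix $\xi\in(0,1/3)$ and let $\lambda=n^{-2/3+\xi}$. Choose $\eps$ so that $\lambda\le\Lambda$. We claim that
\begin{equation}\label{eq:mean}
\bar d(\lambda)^3=(\xi+o(1))\,n\log n.
\end{equation}
The lower bound is Lemma \ref{lem:density}. Since also $\bar d\le D+o(1)$, we have $\bar d=n^{1/3+o(1)}$.

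For the upper bound, consider the graph $\Gamma_y$ of \S\ref{sec:density}, on the event that \eqref{eq:deg} and the codegree bound hold. Let $|W|\ge w:=(n\log n)/\bar d$. By the Cauchy--Schwarz inequality in $G-y$,
\[
\sum_z\deg_W(z)(\deg_W(z)-1)\ge(1-o(1))\,\bar d^{\,2}|W|^2/n.
\]
As there is no $4$-cycle, $\Gamma_y$ is $(w,\beta)$-dense with $\beta=(1-o(1))\bar d^{\,2}/n$. Its maximum degree is at most $(1+o(1))\beta n$, and $\beta n=n^{2/3+o(1)}$.

Put $z(u)=\log Z_{\Gamma_y}(s)$, where $s=n^{-2/3+u}$ and $u\in(0,1/3)$ is fixed. The logarithm of the $j$th term in Lemma \ref{lem:KW}(b) is $O(\beta^{-1}\log n)$ for $j\le1/\beta$. For larger $j$ it is at most $j(\log(s\beta n)+2)-\beta j^2/2$. Also $sw=o(1/\beta)$. Hence
\[
z(u)\le(u^2+o(1))\frac{\log^2n}{2\beta}.
\]
The mean size of a hard-core set at parameter $s$ is $z'(u)/\log n$. For $0<u\le\xi$, Lemma \ref{lem:occ} bounds it below by $(u-o(1))\beta^{-1}\log n$. Integration shows that the last display is an equality at $u=\xi$. Since $z$ is convex, for every small fixed $\eta>0$,
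\[
\frac{z'(\xi)}{\log n}\le\frac{z(\xi+\eta)-z(\xi)}{\eta\log n}\le\Big(\xi+\frac\eta2+o(1)\Big)\frac{\log n}\beta.
\]
The left side is the conditional mean degree of $y$. Taking expectations gives $\bar d\le(\xi+o(1))n\log n/\bar d^{\,2}$, which proves \eqref{eq:mean}.

\paragraph{Step 2: The partition function.}
Let $m_\xi=\frac n2(\xi n\log n)^{1/3}$. The derivative of $\log Z$ with respect to $\log\lambda$ is the increasing function $\E|G|$, and $\log Z(n^{-2/3})\le n^{4/3}$. Integrating \eqref{eq:mean} gives
\begin{equation}\label{eq:Z}
\log Z(n^{-2/3+\xi})=\big(\tfrac34\xi+o(1)\big)m_\xi\log n.
\end{equation}

Suppose that $c<1/3$. By \eqref{eq:mean} and monotonicity, $\lambda_m=n^{-2/3+c+o(1)}$. Then \eqref{eq:mass} and \eqref{eq:Z} give
\[
\log|\G_{n,m,4}|=\log Z(\lambda_m)-m\log\lambda_m+O(\log n)=\big(\tfrac23-\tfrac c4+o(1)\big)m\log n.
\]
For $c\ge1/3$, use $|\G_{n,m,4}|\le Z(\lambda)\lambda^{-m}$ together with \eqref{eq:Z}, and let $\xi\uparrow1/3$. This gives the upper bound of the theorem.

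\paragraph{Step 3: The lower bound for $c\ge1/3$.}
Fix $\xi\in(0,1/3)$ and a small $\eta>0$. On the first $n'=\lceil(1-\eta)n\rceil$ vertices, place any graph of $\G_{n',m',4}$, where $m'=\lfloor\frac{n'}2(\xi n'\log n')^{1/3}\rfloor$. By Step 2, there are $\exp((\frac23-\frac\xi4+o(1))m'\log n)$ choices.

On the other vertices, place a $(q,t)$-lift with $m-m'$ edges. Take $q\asymp n^{1/3}\log n$ and $t=\lfloor(n-n')/(2q^2+2q+2)\rfloor=n^{1/3-o(1)}$. There is room for $\Omega(\eta nq)>m$ edges. Using perfect matchings and one partial matching gives at least
\[
(t!)^{\lfloor(m-m')/t\rfloor}=\exp\big((\tfrac13-o(1))(m-m')\log n\big)
\]
choices. As $\xi\uparrow1/3$ and $\eta\downarrow0$, the limiting ratio $m'/m$ tends to $(3c)^{-1/3}$. Multiplying the two counts completes the proof. \qed

\subsection{The Spectral Gap Above the Threshold}

For $k=4$, Lemma \ref{lem:gap} gives a constant gap whenever $\lambda\le n^{-1/3-\xi}$ with $\xi>0$ fixed. The exponent cannot be improved.

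\begin{theorem}\label{thm:slow}
If $k=4$ and $\lambda=n^{-1/3+\xi}$ with $\xi\in(0,1/3)$ fixed, then $\gap(\lambda)\le n^{-3\xi/2+o(1)}$.
\end{theorem}

\begin{proof}
Take a prime $q\asymp\sqrt{\lambda n}$ small enough that $t=\lfloor n/(2q^2+2q+2)\rfloor\ge e^2/\lambda$. The lifts by perfect matchings have $m_1\asymp nq$ edges, and there are at least $(t/e)^{m_1}$ of them. So $\log Z(\lambda)\ge m_1$. On the other hand, $\log Z(\lambda)\le\log Z(1/N)+\log(\lambda N)\,\E|G|$ and $\log Z(1/N)\le1$. Hence $\bar d\ge n^{1/3+\xi/2-o(1)}$.

Fix two vertices $x,y$, and let $Y$ count the three-edge paths between them. A graph of average degree $d_0$ has at least $nd_0^3$ walks of length three \citep{BR}. For a graph in $\Omega$, at most $2\sum_z\deg(z)^2=O(n^2)$ of these are not paths. By symmetry and Jensen's inequality, $\E Y\ge\bar d^{\,3}/n-O(1)\ge n^{3\xi/2-o(1)}$. Since $Y\le n$, we get $\P(Y\ge\E Y/2)\ge1/n$. Also $\P(Y=0)\ge\P(xy\in G)\ge1/n$.

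The paths counted by $Y$ are edge-disjoint, so Lemma \ref{lem:conc} applies to $\sqrt Y$ with $v=3$ and $\kappa=\min(\gap(\lambda),1)$. Both events above must meet the event in that lemma. Thus $\sqrt{\E Y/2}\le2n^\eta\sqrt{3/\kappa}$ for every fixed $\eta>0$, which is the claimed bound.
\end{proof}

\section{Remaining Questions}\label{sec:open}

We have identified the threshold only for $k=4$. Even there, Theorems \ref{thm:count} and \ref{thm:slow} do not exclude an efficient sampler above it. For even $k\ge6$, the change of behavior in the bounds of \citet{MS} suggests that Theorem \ref{thm:main} should hold with $c_k=(k-2)/(2k-2)$. We have not proved this. The obstacle is that two vertices may be joined by several paths of length $k-2$, which we control only by comparison with $G(n,p)$. For odd $k$, sampling throughout the critical window remains open.

\appendix
\section{Proofs of Auxiliary Lemmas}\label{app}

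\begin{proof}[Proof of Lemma \ref{lem:R}]
The degree bound is Chernoff's inequality.

(a) Call a walk \emph{redundant} if it is not the unique shortest path in $R$ between its ends. For any subgraph of $R$, the matrix $A^a-A_a$ is symmetric and nonnegative. Its $(x,u)$ entry is at most the number of redundant walks of length $a$ from $x$ to $u$. So it suffices to count the redundant walks that start at $x$.

Expose $R$ by breadth-first search from $x$. Let $s_i$ count the non-tree edges found while processing vertices of depth $i$. As long as the degrees are at most $D$, at most $2D^{2i+1}$ pairs are tested for such an edge. So w.o.p.\ $s_i=O(D^{2i+2}/n+\log^2n)$ for all $x$ and all $i<k$.

Consider a walk that does not descend the tree at every step, and suppose it first fails to do so from depth $i\le a-1$. That step either returns to the parent or uses one of at most $s_{i-1}+s_i$ non-tree edges, where $s_{-1}=0$. The number of such walks is at most
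\[
\sum_{i=0}^{a-1}\big(D^{a-1}+2(s_{i-1}+s_i)D^{a-i-1}\big)=O(D^{a-1}\log^2n+D^{2a}/n).
\]
A redundant walk that does descend the tree is determined by its endpoint, and it shares that endpoint with a walk just counted. This at most doubles the count.

(b) The matrix Bernstein inequality \citep{Tropp} gives
\[
\P\big(\|A(R)-\E A(R)\|\ge s\big)\le2n\exp\big(-s^2/(2np+s)\big).
\]
So w.o.p.\ $\|A(R)-p\one\one^\top\|=o(np)$. Split a unit vector as $z=z_+-z_-$ into its positive and negative parts. Then
\[
z^\top Az\ge-2z_+^\top A(R)z_-\ge-2p\|z_+\|_1\|z_-\|_1-o(np)\ge-\tfrac p2\|z\|_1^2-o(np),
\]
and $\|z\|_1^2\le n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:KW}]
We run the procedure of \citet{KW} on an independent set $J$. Start with $W=V(\Gamma)$. While $|W|\ge w$, examine the first vertex $v$ of maximum degree in $\Gamma[W]$. If $v\notin J$, delete it from $W$. If $v\in J$, record it, and delete it together with its neighbors.

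Each record multiplies $|W|$ by at most $1-\beta$, so there are at most $r$ records. The recorded set determines the whole run, and the rest of $J$ lies in the final $W$. This proves (a).

For (b), suppose there are $j$ records. Let $x_i\ge1$ be the number of vertices examined after record $i-1$, up to and including record $i$. These numbers also determine the run. If $n_i$ is the size of $W$ just after record $i$, then $n_0\le n$ and $0\le n_i\le(1-\beta)(n_{i-1}-x_i)$. Hence $\sum_ix_i(1-\beta)^{-(i-1)}\le n$. The number of positive integer points in this simplex is at most its volume, $n^j(1-\beta)^{\binom j2}/j!$. The subsets of the final $W$ have total weight at most $(1+\lambda)^w$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:radius}]
In this proof $p=n^{-1/3}$ and $s=n^{1/3}\log^3n$. We may assume that all degrees in $G(n,p)$ are at most $2n^{2/3}$.

\emph{Reduction to bipartite subgraphs.} Suppose that a graph has at most $s\sqrt{|U||V|}$ edges between any two disjoint sets $U,V$. A random bipartition shows that $\one_U^\top A\one_V\le4s\sqrt{|U||V|}$ for all $U,V$. Split a nonnegative unit Perron vector into $O(\log n)$ dyadic level sets and a remainder with entries below $n^{-2}$. The Cauchy--Schwarz inequality then gives $\|A\|=O(s\log n)\le\sigma$.

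It therefore suffices to exclude a $C_4$-free bipartite subgraph with parts $U,V$ and $m_0>s\sqrt{|U||V|}$ edges. Put $a=m_0/(2|U|)$ and $b=m_0/(2|V|)$. Then
\begin{equation}\label{eq:ab}
ab>\frac{s^2}4,\qquad|U|\le\frac{nb}{\max(a,b)},\qquad|V|\le\frac{na}{\max(a,b)}.
\end{equation}
Set $a_v=a$ on $U$ and $a_v=b$ on $V$. Repeatedly deleting vertices with $\deg(v)<a_v$ removes fewer than $m_0$ edges. It leaves a nonempty graph $H$ with $\deg(v)\ge a_v$ for all its vertices. In particular $a,b\le2n^{2/3}$, and so $a,b\ge(\log^6n)/8$.

\emph{Building $H$ one vertex at a time.} Dismantle $H$ by always deleting a vertex that minimizes $\deg(v)/a_v$, and rebuild it in the reverse order. Let $j_v$ be the degree of $v$ when it is added. Fix $a$, $b$, the order, the sides and the numbers $j_v$. We claim that, given the graph built so far,
\begin{equation}\label{eq:choices}
p^{j_v}\cdot\#\{\text{possible neighborhoods of }v\}\le\exp(-2j_v+o(a_v)).
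\end{equation}
By symmetry let $v\in U$, and write $j=j_v=ta$. If $t<\log^{-2}n$, the trivial bound $n^j$ suffices.

Otherwise, each vertex of $V$ present so far has degree at least $tb-1\ge tb/2$ before $v$ is added. Let $\Gamma$ join two of these vertices if they already have a common neighbor. The neighborhood of $v$ must be independent in $\Gamma$. Put $u=nb/\max(a,b)$, which bounds $|U|$. If $|W|\ge w:=4u/(tb)$, then
\[
\sum_{z\in U}\deg_W(z)(\deg_W(z)-1)\ge\frac{(|W|tb/2)^2}{2u}.
\]
Since $H$ is $C_4$-free, $\Gamma$ is $(w,\beta)$-dense with $\beta=\min(\frac12,t^2b^2/(8u))$. By \eqref{eq:ab},
\[
j\beta\ge\min\Big(\frac j2,\frac{t^3(ab)^{3/2}}{8n}\Big)=\Omega(\log^3n),\qquad\frac{pw}j\le\frac{4pn}{t^2ab}=o(1).
\]
So $r\log(n+1)=o(j)$ in Lemma \ref{lem:KW}(a). The left side of \eqref{eq:choices} is then at most $(n+1)^r(ep(w+r)/j)^j\le e^{-2j}$.

\emph{The union bound.} We have $2\sum_vj_v\ge\sum_va_v$. If $H$ has $h$ vertices, the product of the bounds \eqref{eq:choices} is thus at most $\exp(-h(\log^6n)/16)$. There are $n^{O(h)}$ choices of the data that we fixed. Summing over $h$, the expected number of such graphs $H$ in $G(n,p)$ is $n^{-\omega(1)}$.
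\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
This is the moment argument of \citet{AS}. Let $g=(h-\E h)\sqrt{\kappa/v}$. On the event in the hypothesis, each increment of $g$ is at most $1$ in absolute value, and so
\[
\sum_{e\in G}\big(g(G)^q-g(G-e)^q\big)^2\le\kappa q^2(|g(G)|+1)^{2q-2}.
\]
Off this event, the left side is at most $\kappa n^{O(q)}$. The gap inequality applied to $g^q$ gives, for each fixed $q$,
\[
\E g^{2q}\le(\E g^q)^2+q^2\,\E(|g|+1)^{2q-2}+o(1).
\]
The middle term is at most $\frac12\E g^{2q}+O_q(1)$. Induction over $q=1,2,4,\dots$ shows that every fixed moment of $g$ is bounded. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:occ}]
We follow the method of \citet{DJPR}. Let $J$ be the hard-core set and $u$ a uniform vertex. Condition on $u$ and on the part $J'$ of $J$ outside the closed neighborhood of $u$. Let $U$ be the set of neighbors of $u$ that have no neighbor in $J'$. The rest of $J$ is a hard-core set in $\Gamma[U\cup\{u\}]$.

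The vertex $u$ is occupied with conditional probability at least $\lambda(1+\lambda)^{-|U|-1}$. By Jensen's inequality, $\alpha\ge\lambda\exp(-\lambda-\lambda\E|U|)$. Each vertex of $U$ has degree at most $t+1$ in $\Gamma[U\cup\{u\}]$, so it is occupied with conditional probability at least $\lambda(1+\lambda)^{-t-2}$. The expected number of occupied neighbors of $u$ is at most $\alpha\Delta_\Gamma$. Hence $\lambda\E|U|\le(1+\lambda)^{t+2}\alpha\Delta_\Gamma$, and the lemma follows.
\end{proof}

\end{document}
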